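\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[letterpaper,margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\title[Divergent eigenfunction expansions]{A counterexample to almost everywhere convergence of eigenfunction expansions in smooth domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Carleson's theorem is the pointwise counterpart of Littlewood--Paley theory for arbitrary frequency intervals. We show that it does not extend to the spectral intervals of the Laplacian in smooth domains. In every dimension $d\ge2$ there are a bounded $C^\infty$ domain and a continuous, compactly supported function whose Dirichlet eigenfunction expansion diverges on all but an arbitrarily small fraction of the domain. The divergence takes place outside the support of the function, so almost everywhere localization fails as well. For $d\ge3$ the logarithm in the Rademacher--Menshov condition cannot be replaced by any function of slower growth. Such examples exist on every manifold, and on the torus for smooth metrics arbitrarily close to the flat one. The proof makes a small perturbation of the boundary act, on one high transverse mode, as a prescribed finite matrix.
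\end{abstract}
\maketitle

\section{Introduction and main results}

Let $D\subset\R^d$ be a bounded domain with $C^\infty$ boundary, and let $A=-\Delta$ carry the Dirichlet condition. Its eigenvalues are $\lambda_j$, with orthonormal eigenfunctions $\varphi_j$. For an interval $I$ and $\lambda\in\R$ put
\[
S_If=\1_I(A)f=\sum_{\lambda_j\in I}\langle f,\varphi_j\rangle\varphi_j,
\qquad S_\lambda=S_{(-\infty,\lambda]},\qquad S^*f=\sup_\lambda|S_\lambda f|.
\]
We use the same notation for other self-adjoint elliptic operators that are bounded below. A family $\mathcal I$ of disjoint intervals has the square function
\[
T_{\mathcal I}f=\Big(\sum_{I\in\mathcal I}|S_If|^2\Big)^{1/2},
\]
and orthogonality gives $\norm{T_{\mathcal I}f}_2\le\norm f_2$.

\subsection{The endpoint for spectral intervals}
For Fourier projections on the line, Rubio de Francia \cite{RF85} bounded $T_{\mathcal I}$ on $L^p$, $2\le p<\infty$. He conjectured a bound on $L^2(w)$ for $w\in A_1$. Shakhmurov and Shahmurov \cite{SS26} recently disproved this conjecture; see also Kr\'ol \cite{Krol26}. By freezing coefficients, they carried the failure over to the spectral intervals of general elliptic operators \cite[Theorem~10.1]{SS26}. They left the case of manifolds aside.

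This raises the question of what does survive for such operators. When $d\ge2$ the exponents $p\ne2$ are already excluded, by Fefferman's ball multiplier theorem and transplantation \cite{Fef71,KST82}. The remaining issue is whether anything beyond orthogonality holds at $p=2$. On the line the strongest statements of this kind let the intervals depend on the point. They are Carleson's theorem \cite{Car66} and its variational form \cite{OSTTW12}. For the Laplacian the corresponding problem is the classical one of Luzin: does
\begin{equation}\label{eq:luzin}
S_\lambda f(x)\longrightarrow f(x)\quad\text{almost everywhere, for every }f\in L^2(D)\,?
\end{equation}
This too is a weighted question. By Nikishin's theorem \cite{Nik70}, \eqref{eq:luzin} holds exactly when $S^*$ maps $L^2$ into $L^{2,\infty}(w)$ for \emph{some} weight $w>0$.

\subsection{Results}
The answer to \eqref{eq:luzin} is negative, already in the plane.

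\begin{theorem}[Divergence in a smooth domain]\label{thm:domain}
Let $d\ge2$ and $0<\varepsilon<1$. There are a bounded $C^\infty$ domain $D\subset\R^d$, a real function $f\in C_c(D)$, and a measurable set $E\subset D\setminus\supp f$ with $|E|>(1-\varepsilon)|D|$, such that
\begin{equation}\label{eq:div}
\limsup_{\lambda\to\infty}|S_\lambda f(x)|=\infty\qquad(x\in E).
\end{equation}
The domain can be taken arbitrarily close in $C^\infty$ to a smooth convex domain that depends only on $d$ and $\varepsilon$.
\end{theorem}

The Rademacher--Menshov theorem, which holds for every orthogonal series \cite{KS89}, and Weyl's law show that \eqref{eq:luzin} is true when $\log(2+A)f\in L^2$. From dimension three on, this cannot be improved in the class of smooth domains.

\begin{theorem}[The logarithm is sharp]\label{thm:weyl}
Let $d\ge3$, and let $\omega:[0,\infty)\to[1,\infty)$ be nondecreasing with $\omega(\lambda)=o(\log\lambda)$ as $\lambda\to\infty$. Then $D$ and $f$ in Theorem~\ref{thm:domain} can be chosen so that, in addition,
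\[
\sum_j\omega(\lambda_j)^2|\langle f,\varphi_j\rangle|^2<\infty.
\]
\end{theorem}

The boundary is not essential.

\begin{theorem}[Manifolds]\label{thm:manifold}
Let $(M,g_0)$ be a complete Riemannian manifold of dimension $d\ge2$ and $O\subset M$ a nonempty open set. There are a smooth metric $g$, equal to $g_0$ outside a compact subset of $O$, and a real $f\in C_c(O)$, such that \eqref{eq:div} holds for $A=-\Delta_g$ on a set $E\subset O\setminus\supp f$ of positive measure.

If $M=O=\R^d/2\Z^d$ is the flat torus, $g$ can be taken arbitrarily close to $g_0$ in $C^\infty$, and $E$ can have relative measure greater than $1-\varepsilon$. In both cases, if $d\ge3$ and $\omega$ is as in Theorem~\ref{thm:weyl}, we may also require $\omega(A)f\in L^2$.
\end{theorem}

\subsection{Partial results and the difficulty of the endpoint}
The convergence problem for elliptic operators is surveyed in \cite{AIN76}. The positive $L^2$ result that holds in general is the Rademacher--Menshov condition above; see Meaney \cite{Mea82} for compact manifolds. The known negative results concern other exponents \cite{AIN76,KST82}. To our knowledge, no example of divergence on a set of positive measure was known in $L^2$ for the Laplacian of a smooth domain or of a smooth closed manifold.

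Off the support of $f$, more is true in flat spaces. Carbery and Soria \cite{CS88} proved that $S_\lambda f\to0$ almost everywhere outside $\supp f$ for every $f\in L^2(\R^d)$. Ashurov \cite{Ash19} proved the same on the flat torus. Theorem~\ref{thm:manifold} shows that a smooth perturbation of the metric destroys both results.

Freezing coefficients, as in \cite{KST82,SS26}, can only transfer a failure already present for constant coefficients. For localization there is no such failure, and for convergence in $L^2$ none is known. Our obstruction is of another kind. It uses clusters of eigenvalues inside spectral windows of length two.

\subsection{How the construction arises}
Consider a slab of thickness $(1+W(y))^{-1/2}$ over a base with coordinate $y\in\R^{d-1}$. On the transverse mode of frequency $k$, the Laplacian acts approximately as $k^2-\Delta_y+k^2W$. Taking $W=Q/k^2$ with $k$ large, we realize \emph{any} smooth potential $Q$ by an arbitrarily small perturbation of the boundary.

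Next we choose $Q$ so that the base splits into weakly coupled cells. The low spectrum of $-\Delta_y+Q$ then reproduces a finite matrix, whose graph records which cells touch. A one-dimensional base allows only paths. A base of higher dimension also allows stars. Both kinds of matrix can have large spectral partial sums, and the star produces the full logarithm of Menshov's theorem.

Finally, $Q$ vanishes outside thin necks between the cells. Most of the boundary therefore stays exactly flat, and the construction can be repeated there at a much higher frequency. Sections~\ref{sec:matrices}--\ref{sec:lift} carry out one stage, and Section~\ref{sec:single} assembles the stages. Section~\ref{sec:line} returns to the square function.

\section{Two matrices with large spectral partial sums}\label{sec:matrices}

Put $m=d-1$ and $B_0=[0,1]^m$. All functions and vectors are real, and $\norm{\cdot}$ denotes the $L^2$ norm.

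A \emph{model} consists of a division of $B_0$ into cells $\Omega_0,\dots,\Omega_N$ and a symmetric matrix $J$ of order $N+1$. If $m=1$, the cells are consecutive intervals, and consecutive cells are called adjacent. If $m\ge2$, then $N=n^m$. The cells $\Omega_1,\dots,\Omega_N$ are the balls of radius $1/(4n)$ concentric with the cubes of the grid of side $1/n$. The cell $\Omega_0$ is the rest of $B_0$, and it is adjacent to every ball.

We require $J_{ij}<0$ for adjacent cells and $J_{ij}=0$ for all other $i\ne j$. The eigenvalues must satisfy $0=\mu_0<\mu_1<\dots<\mu_N$. By the Perron--Frobenius theorem, the kernel of $J$ is spanned by a unit vector $p$ with positive entries. The model has \emph{complexity at most} $R\ge2$ if $N,\mu_N\le R$ and all the numbers
\[
|\Omega_i|,\qquad p_i,\qquad \mu_{l+1}-\mu_l,\qquad |J_{ij}|\ \text{ for adjacent cells}
\]
are at least $1/R$.

Let $\Pi_l=\1_{[0,\mu_l]}(J)$, and define an isometry $\iota:\R^{N+1}\to L^2(B_0)$ by
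\[
\iota\xi=\sum_i\xi_i|\Omega_i|^{-1/2}\1_{\Omega_i}.
\]
The model has \emph{gain} $L$ if there is a vector $\xi$ such that
\begin{equation}\label{eq:gain}
|\iota\xi|\le1,\qquad
\big|\{\max_l|\iota\Pi_l\xi|\ge L\}\big|\ge c_0 .
\end{equation}
Here $c_0>0$ is a constant depending only on $m$, fixed by the next two lemmas.

\begin{lemma}[A path]\label{lem:path}
For $m=1$ there are models with arbitrarily large gain.
\end{lemma}

\begin{proof}
Let $r_0,r_1,\dots$ be the Rademacher functions on $[0,1)$. For a dyadic interval $K$ of length $2^{-j}$, let $h_K=|K|^{-1/2}r_j\1_K$ be its Haar function. We first find orthonormal polynomials that imitate the Haar system.

Consider a probability measure $\nu$ with atoms $x_0<\dots<x_q$, whose masses are the lengths of consecutive dyadic intervals $K_0,\dots,K_q$ partitioning $[0,1)$. Identify $L^2(\nu)$ with the functions that are constant on each $K_i$. Now halve one $K_i$, and replace $x_i$ by two atoms $x_i\pm\tau$ of half the mass. As $\tau\to0$ the moments converge. Hence the orthonormal polynomials of degree at most $q$, viewed as step functions, converge to the old ones. The polynomial of degree $q+1$ is a unit vector orthogonal to them, so it converges to $h_{K_i}$ up to sign.

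Start from one atom and halve $N=2^n-1$ times, so as to obtain $2^n$ equal atoms. Then $P_0=1$, and the orthonormal polynomials $P_1,\dots,P_N$ are as close as we wish to the functions $\pm h_K$, $|K|>2^{-n}$, in some order. Let $J$ be the matrix of multiplication by $x-x_0$ in the basis $(-1)^iP_i$, the $P_i$ having positive leading coefficients. It is tridiagonal with negative off-diagonal entries and has simple spectrum. In our identification, $\Pi_l$ is multiplication by the indicator of $[0,(l+1)2^{-n})$.

Give $\Omega_0$ the length $1/(n+1)$, and give the cell belonging to $K$ the length $|K|/(n+1)$. Take $\xi_0=0$ and $\xi_i=\pm|\Omega_i|^{1/2}$ for $i\ge1$, with the signs for which $\xi$ approximates
\[
g=(n+1)^{-1/2}(r_0+\dots+r_{n-1}).
\]
Then $|\iota\xi|\le1$. Suppose $|K|=2^{-j}$, let $z$ be the midpoint of $K$, and let $s_K$ be the value of $r_0+\dots+r_{j-1}$ on $K$. Then
\[
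\int_0^z g\,h_K=\frac{s_K+1}2\Big(\frac{|K|}{n+1}\Big)^{1/2}.
\]
If the approximation is close enough, it follows that $\max_l|\iota\Pi_l\xi|\ge|s_K|/2-1$ on the cell of $K$. The cells with $|s_K|\le2L+2$ have total length
\[
\frac1{n+1}\sum_{j<n}\big|\{|r_0+\dots+r_{j-1}|\le2L+2\}\big| .
\]
For fixed $L$ this tends to zero as $n\to\infty$, by the central limit theorem.
\end{proof}

\begin{lemma}[A star]\label{lem:star}
For $m\ge2$ and all large $N=n^m$ there is a model of complexity at most $N^2$ with gain $c\log N$, where $c=c(m)>0$.
\end{lemma}

\begin{proof}
Put $\gamma_j=\prod_{r=1}^j(1-\frac1{2r})\asymp(j+1)^{-1/2}$. Computing residues gives
\[
\Phi(z):=\frac{\prod_{j=0}^N(z-j)}{\prod_{i=1}^N(z-i+\frac12)}
=z-\frac N2-\sum_{i=1}^N\frac{b_i^2}{z-i+\frac12},
\]
where $b_i>0$ and $b_i^2=i\gamma_i\,(N+1-i)\gamma_{N+1-i}$. Define
\[
J_{00}=N/2,\qquad J_{ii}=i-\tfrac12,\qquad J_{0i}=J_{i0}=-b_i\qquad(1\le i\le N).
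\]
If $\delta_0$ is the coordinate vector with index zero, then $\langle(z-J)^{-1}\delta_0,\delta_0\rangle=1/\Phi(z)$. So the eigenvalues are $\mu_j=j$, $0\le j\le N$. The residue of $1/\Phi$ at $j$ is $\gamma_j\gamma_{N-j}$. The eigenvalue equation now shows that the unit eigenvector for $\mu_j$ has entries
\[
\xi^{(j)}_0=(\gamma_j\gamma_{N-j})^{1/2},\qquad
\xi^{(j)}_i=\frac{b_i\,\xi^{(j)}_0}{i-\frac12-j}.
\]
We have $b_i\gtrsim N^{1/4}$ and $p_0\asymp N^{-1/4}$, so $p_i\gtrsim1/N$. Since each ball has measure comparable to $1/N$, the complexity is at most $N^2$ for large $N$.

For $N/4\le i\le3N/4$ we have $b_i\gtrsim N^{1/2}$. Also $\gamma_j\gamma_{N-j}\gtrsim1/N$ for all $j$. Therefore
\[
(\Pi_{i-1}\delta_0)_i=b_i\sum_{j=0}^{i-1}\frac{\gamma_j\gamma_{N-j}}{i-\frac12-j}\gtrsim\frac{\log N}{\sqrt N}.
\]
Take $\xi=|\Omega_0|^{1/2}\delta_0$. Then $\iota\xi=\1_{\Omega_0}$, and $\max_l|\iota\Pi_l\xi|\gtrsim\log N$ on about half of the balls.
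\end{proof}

\section{Spatial realization: cells coupled through thin necks}\label{sec:necks}

We now replace the matrix by a Schr\"odinger operator. Two features of the result will matter. All losses are polynomial in the complexity. Moreover the quasimodes are supported in $B_0$, so they do not feel the potential elsewhere.

\begin{lemma}[Compactly supported quasimodes]\label{lem:quasi}
There is $C_0=C_0(m)$ with the following property. Given a model of complexity at most $R$ and $0<t\le R^{-C_0}$, there is a smooth $Q$, compactly supported in the interior of $B_0$, with
\[
|\supp Q|\le R^{C_0}t,\qquad \norm Q_{C^K}\le C_{K,m}\,t^{-K-5}\quad(K\ge0).
\]
For each unit vector $\xi$ with $J\xi=\mu\xi$, there is $u\in H^2(\R^m)$, supported in $B_0$, such that
\begin{equation}\label{eq:quasi}
\norm{u-\iota\xi}\le R^{C_0}t^{1/2},\qquad
\norm{(-\Delta+Q-t\mu)u}\le R^{C_0}t^{3/2},\qquad
\norm u_{H^2}\le C_mt^{-5}.
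\end{equation}
\end{lemma}

\begin{proof}
Constants $C$ depend only on $m$, and $C_0$ is chosen large at the end.

\emph{1. The potential.} For $r=1,\dots,6$ put $B_r=[rt,1-rt]^m$. The \emph{neck} between two adjacent cells consists of the points within distance $t$ of their common boundary. The \emph{core} $\Omega_i'$ is what remains of $\Omega_i\cap B_6$ when the necks are removed. The necks are disjoint and lie in $B_6$. The complement of the cores in $B_0$ has measure at most $R^Ct$. Set
\[
h_i=p_i|\Omega_i|^{-1/2}\in[R^{-1},R],\qquad
c_{ij}=-J_{ij}p_ip_j\in[R^{-3},R]\quad\text{for adjacent cells}.
\]

We define a smooth function $0<h\le R$ on $B_0$, equal to $h_i$ on $\Omega_i'$. On a neck, $h$ depends only on a variable $\rho\in[\rho_0-t,\rho_0+t]$. This is the coordinate if $m=1$, and the distance to the center of the ball if $m\ge2$. Let $\alpha(\rho)$ be $1$ in the first case, and the area of the sphere of radius $\rho$ in the second.

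Fix $\beta\in C_c^\infty(-1,1)$ with $0\le\beta\le1$ and $\beta=1$ on $[-\frac12,\frac12]$. On the neck, join the two end values of $\log h$ by a fixed monotone smooth step, rescaled to length $2t$. Then subtract $\kappa\beta((\rho-\rho_0)/t)$, with $\kappa\ge0$ chosen so that
\begin{equation}\label{eq:resistance}
\int_{\rho_0-t}^{\rho_0+t}\frac{\dd\rho}{\alpha h^2}=\frac1{tc_{ij}}.
\end{equation}
The left side is at most $R^Ct$ when $\kappa=0$, and is always at least $R^{-C}te^{2\kappa}$. Hence a solution exists and satisfies $\kappa\le C\log(1/t)$.

In $B_5\setminus B_6$, use a smooth cutoff at scale $t$ to pass from the value of $\log h$ on the neighboring core to $\log t^7$. Outside $B_5$ put $h=t^7$. Finally, take a cutoff $0\le\zeta\le1$ at scale $t$, equal to one on $B_3\setminus B_4$ and supported in $B_2\setminus B_5$. Define
\[
Q=\frac{\Delta h}h+t^{-5}\zeta,\qquad H=-\Delta+Q .
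\]
The derivatives of $\log h$ of order $l$ are $O_l(t^{-l}\log(1/t))$, and $Q$ vanishes on the cores. This gives the stated bounds for $Q$.

\emph{2. Energy estimates.} Let $\psi\in C_c^\infty(\R^m)$ and $\phi=\psi/h$ on $B_0$. In this step and the next, all norms are taken over $B_0$. Write
\[
X=t\norm\psi+\norm{H\psi},\qquad\text{so that}\qquad\norm\psi\norm{H\psi}\le X^2/t .
\]
For Lipschitz $v$ with compact support in the interior of $B_0$, integration by parts gives
\begin{equation}\label{eq:form}
\langle H\psi,hv\rangle=\int h^2\nabla\phi\cdot\nabla v+t^{-5}\int\zeta\psi hv .
\end{equation}
Taking $v=\eta^2\phi$, where $0\le\eta\le1$ is a cutoff at scale $t$, we obtain
\[
\int h^2|\nabla(\eta\phi)|^2+t^{-5}\int\zeta\eta^2\psi^2\le X^2/t+\int|\nabla\eta|^2\psi^2 .
\]
First let $\eta=1$ on $B_2$, with support in $B_1$. This yields
\begin{equation}\label{eq:rough}
\int_{B_2}h^2|\nabla\phi|^2\le Ct^{-4}X^2,\qquad \int\zeta\psi^2\le CtX^2 .
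\end{equation}
Next let $\eta=\eta_0$, where $\eta_0=1$ on $B_4$ and $\eta_0$ is supported in $B_3$. Then $|\nabla\eta_0|^2\le Ct^{-2}\zeta$, and \eqref{eq:rough} gives
\begin{equation}\label{eq:fine}
\int_{B_4}h^2|\nabla\phi|^2\le CX^2/t .
\end{equation}

Let $\phi_i$ be the mean of $\phi$ on $\Omega_i'$. Let $\phi_{ij}$ be its mean on the sphere, or its value at the point, where this core meets the neck towards $\Omega_j$. The trace and Poincar\'e inequalities give
\begin{equation}\label{eq:poincare}
|\phi_{ij}-\phi_i|\le R^C\norm{\nabla\phi}_{L^2(\Omega_i')}\le R^Ct^{-1/2}X .
\end{equation}
For intervals and balls the first inequality follows by scaling. The perforated core $\Omega'_0$ is a union of $N$ boxes with one ball removed from each. After dilation by $n$, these pieces and the unions of two neighbors have uniformly controlled shape. We apply the inequalities there and chain them through at most $N$ neighbors. The second inequality in \eqref{eq:poincare} follows from \eqref{eq:fine}.

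\emph{3. The matrix appears.} Put $a_i=\xi_i/p_i$, so $|a_i|\le R$. Let $v=a_i$ on $\Omega_i'$. On the neck where $\rho$ increases from $\Omega_i$ to $\Omega_j$, let $v$ be the function of $\rho$ with
\[
\alpha h^2v'=tc_{ij}(a_j-a_i).
\]
By \eqref{eq:resistance}, it joins $a_i$ to $a_j$ monotonically. Outside $B_6$, let $v$ be $\eta_0$ times its value on the neighboring core. Since $hv=\iota\xi$ on the cores,
\begin{equation}\label{eq:step}
\norm{hv-\iota\xi}\le R^Ct^{1/2}.
\end{equation}

Insert this $v$ in \eqref{eq:form}. Outside the necks, $\nabla v$ and $\zeta$ are supported where $h=t^7$. By \eqref{eq:rough}, these parts contribute $O(RtX)$. The neck between $\Omega_i$ and $\Omega_j$ contributes exactly $tc_{ij}(a_i-a_j)(\phi_{ij}-\phi_{ji})$. By \eqref{eq:poincare},
\[
\langle H\psi,hv\rangle=t\sum_{\{i,j\}\ \mathrm{adjacent}}c_{ij}(a_i-a_j)(\phi_i-\phi_j)+O(R^Ct^{1/2}X).
\]
The equation $Jp=0$ implies $\sum_jc_{ij}(a_i-a_j)=p_i(J\xi)_i=\mu p_i\xi_i$, where $j$ runs over the cells adjacent to $\Omega_i$. Thus the sum above equals $\mu\sum_i\xi_ip_i\phi_i$. Now $p_i\phi_i$ is $|\Omega_i|^{1/2}$ times the mean of $\psi$ on $\Omega'_i$. Consequently
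\[
\sum_i\xi_ip_i\phi_i=\langle\psi,\iota\xi\rangle+O(R^Ct^{1/2}\norm\psi).
\]
Combining these estimates with \eqref{eq:step} and $\mu\le R$, we obtain
\begin{equation}\label{eq:apriori}
|\langle(H-t\mu)\psi,\iota\xi\rangle|\le R^Ct^{1/2}\big(t\norm\psi+\norm{(H-t\mu)\psi}\big).
\end{equation}

\emph{4. Duality.} Apply the Hahn--Banach theorem on the subspace of $L^2(B_0)\oplus L^2(B_0)$ formed by the pairs $(t\psi,(H-t\mu)\psi)$. By \eqref{eq:apriori}, there are $g_1,g_2\in L^2(B_0)$ of norm at most $R^Ct^{1/2}$ such that
\[
\langle(H-t\mu)\psi,\iota\xi-g_2\rangle=t\langle\psi,g_1\rangle\qquad(\psi\in C_c^\infty(\R^m)).
\]
Extend $u=\iota\xi-g_2$ and $g_1$ by zero. Then $(H-t\mu)u=tg_1$ in the sense of distributions on all of $\R^m$. In particular $\norm{\Delta u}\le Ct^{-5}$, so $u\in H^2(\R^m)$ and \eqref{eq:quasi} holds.
\end{proof}

\section{Frequency lift: a single transverse mode}\label{sec:lift}

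Fix an open cube $Y_0\subset\R^m$. Call $W\in C_c^\infty(Y_0)$ \emph{admissible} if $\norm W_{C^2}\le1/2$, and put $a=(1+W)^{-1/2}$. We treat two geometries together.
\begin{itemize}
\item[(D)] Start with a smooth bounded domain in $\R\times\R^m$ whose part over $Y_0$ is $(0,1)\times Y_0$. Replace that part by $\{(x,y):y\in Y_0,\ 0<x<a(y)\}$, and put $\theta=x/a(y)$.
\item[(M)] Start with a complete manifold containing the Riemannian product $(\R/2\Z)\times Y_0$. Replace the metric there by $a(y)^2\dd\theta^2+|\dd y|^2$.
\end{itemize}
In each case $A$ is the resulting nonnegative Laplacian, with the Dirichlet condition in (D).

For $e\in L^2(0,1)$ and compactly supported $u\in L^2(Y_0)$, define
\[
[e,u]=a(y)^{-1/2}e(\theta)u(y),
\]
extended by zero. In case (M) we extend $e$ to an odd function and divide by $\sqrt2$. Thus $\norm{[e,u]}=\norm e\norm u$ in both cases.

If $e\in H^2\cap H^1_0$ and $u\in H^2$, then $[e,u]$ belongs to the domain of $A$. Suppose that $W$ and its first two derivatives are bounded by $\sigma\le1/2$ on $\supp u$. Direct differentiation gives
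\begin{equation}\label{eq:lift}
\begin{gathered}
A[e,u]=[-e'',(1+W)u]+[e,-\Delta u]+\mathcal E,\\
\norm{\mathcal E}\le C_d\big(\sigma\norm e_{H^1}+\sigma^2\norm e_{H^2}\big)\norm u_{H^1}.
\end{gathered}
\end{equation}
Indeed, in (D) each $y$-derivative that falls on $a^{-1/2}e(x/a)$ produces a derivative of $a$. The term containing $e''$ carries the factor $|\nabla a|^2$. In (M) the error is simply $[e,ua^{-1/2}\Delta a^{1/2}]$.

For $k\in\pi\mathbb N$ put $e_k(\theta)=\sqrt2\sin k\theta$. Fix a nonnegative $\chi\in C_c^\infty(0,1)$ with $\int\chi=1$. Let $\omega$ be as in Theorem~\ref{thm:weyl} if $m\ge2$, and let $\omega\equiv1$ if $m=1$.

\begin{proposition}[One stage]\label{prop:stage}
Let $Y$ be the union of finitely many disjoint congruent open cubes with closures in $Y_0$. Let $0<\eta<1$ and $K\ge2$. There are arbitrarily large $k\in\pi\mathbb N$ for which one can find $W_*,F\in C_c^\infty(Y)$, a set $G\subset Y$, and at most $k$ intervals $I_l\subset[k^2-1,k^2+1]$, with the following properties.
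\begin{enumerate}
\item $\norm{W_*}_{C^K}\le k^{-3/2}$ and $|\supp W_*|\le\eta$.
\item $\omega(2k^2)\norm F_\infty\le\eta$ and $\norm F_{H^2}\le k^{1/4}$.
\item $G$ occupies at least the fraction $c_0$ of each cube.
\item If $W$ is admissible and $\norm{W-W_*}_{C^2(Y)}\le k^{-3}$, then
\[
\max_l\big|S_{I_l}[\chi e_k,F]\big|\ge1/\eta
\]
at all points with $y\in G$, except on a set of measure at most $\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Constants may depend on $d,Y,\chi,\eta,K$, but not on the model or on $R$. Take a model of complexity at most $R$ and gain $L$, with $\xi$ as in \eqref{eq:gain}. We will choose $L$ and $R$ large. Put
\[
t=R^{-2C_0-20},
\]
and let $k$ be the least multiple of $\pi$ exceeding $t^{-2K-20}$. Thus $R^{C_0}t^{1/2}=R^{-10}$ and $k\ge t^{-24}$.

Write the cubes as $y_b+sB_0$, up to boundaries. For a function $u$ supported in $B_0$, put $u^\sharp(y)=\sum_bu((y-y_b)/s)$. With $Q$ from Lemma~\ref{lem:quasi}, define
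\[
W_*=k^{-2}s^{-2}Q^\sharp .
\]
Property (1) holds for large $R$. Let $G$ be the union of the copies of the set in \eqref{eq:gain}. This gives (3).

Restrict $\iota\xi$ to $B_2$ and mollify it at scale $t$. We obtain a smooth $F_0$, compactly supported in the interior of $B_0$, with
\[
|F_0|\le1,\qquad \norm{F_0-\iota\xi}\le R^{-10},\qquad\norm{F_0}_{H^2}\le Ct^{-2}.
\]
Here $C_0$ has been enlarged once if necessary. Put $F=\eta F_0^\sharp/\omega(2k^2)$. Then (2) holds for large $R$. It remains to prove (4). For $W$ as in (4), we may use \eqref{eq:lift} on $\overline Y$ with $\sigma=2k^{-3/2}$.

\emph{The resonant mode.} Let $\xi^{(j)}$ be the unit eigenvectors of $J$, and let $u_j$ be the corresponding functions in Lemma~\ref{lem:quasi}. Set
\[
U_j=[e_k,u_j^\sharp],\qquad \Lambda_j=k^2+s^{-2}t\mu_j .
\]
By \eqref{eq:lift} and \eqref{eq:quasi},
\[
\norm{(A-\Lambda_j)U_j}\le C\big(tR^{-10}+k^{-1}+k^{-1/2}t^{-5}\big)\le CtR^{-10}.
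\]
The middle term comes from $k^2(W-W_*)$, and the last from $\mathcal E$. For $0\le l\le N$ define
\[
I_l=\big[k^2-s^{-2}t,\ \Lambda_l+s^{-2}t/(2R)\big].
\]
For large $R$ there are at most $k$ of these intervals, and they lie in $[k^2-1,k^2+1]$. Their endpoints are at distance at least $s^{-2}t/(2R)$ from every $\Lambda_j$. The spectral theorem therefore gives
\[
\norm{S_{I_l}U_j-\1_{\{j\le l\}}U_j}\le CR^{-9}.
\]
Expand $\xi$, which has length at most one, in the eigenvectors. Using \eqref{eq:quasi} again, we get
\begin{equation}\label{eq:intertwine}
\big\|S_{I_l}[e_k,F_0^\sharp]-[e_k,(\iota\Pi_l\xi)^\sharp]\big\|\le CR^{-8}.
\end{equation}

\emph{The other transverse modes.} Write $\chi e_k=c_ke_k+e^\perp$ with $e^\perp$ orthogonal to $e_k$. Then $c_k=1+O(1/k)$. The other Dirichlet eigenvalues of $(0,1)$ are at distance at least $\pi k$ from $k^2$. Hence $-\tilde e''-k^2\tilde e=e^\perp$ has a solution in $H^2\cap H_0^1$ with
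\[
\norm{\tilde e}\le C/k,\qquad\norm{\tilde e}_{H^1}\le C,\qquad\norm{\tilde e}_{H^2}\le Ck .
\]
By \eqref{eq:lift},
\[
\big\|[e^\perp,F_0^\sharp]-(A-k^2)[\tilde e,F_0^\sharp]\big\|\le Ck^{-1/2}\norm{F_0}_{H^2}.
\]
Since $\norm{S_{I_l}(A-k^2)}\le1$ as an operator, it follows that
\[
\norm{S_{I_l}[e^\perp,F_0^\sharp]}\le Ck^{-1/2}t^{-2}\le CR^{-8}.
\]
Thus \eqref{eq:intertwine} remains true when $e_k$ is replaced by $\chi e_k$ in its first term.

\emph{The lower bound.} There are at most $R+1$ values of $l$. The maximum of the errors in the modified \eqref{eq:intertwine} therefore has $L^2$ norm at most $CR^{-7}$. For large $R$ it is at most one outside a set of measure $\eta/2$. Outside another set of measure $\eta/2$, we have $|e_k(\theta)|\ge c$, with $c>0$ independent of $k$. At the remaining points with $y\in G$,
\[
\max_l\big|S_{I_l}[\chi e_k,F]\big|\ge\frac{\eta}{\omega(2k^2)}\Big(\frac{cL}2-1\Big).
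\]
So it suffices to make $L/\omega(2k^2)$ large.

If $m=1$, then $\omega\equiv1$. Choose $L$ by Lemma~\ref{lem:path}, and then take $R$ as large as needed. If $m\ge2$, use Lemma~\ref{lem:star} with $R=N^2$. Then $L\gtrsim\log N$ and $\log k\le C\log N$. Hence $\omega(2k^2)=o(L)$ as $N\to\infty$.
\end{proof}

\section{A single domain and a single function}\label{sec:single}

\begin{proof}[Proof of Theorems~\ref{thm:domain}--\ref{thm:manifold}]
We work in either geometry of Section~\ref{sec:lift}. If $m\ge2$ and no $\omega$ is prescribed, take $\omega\equiv1$. Fix a small $\eta_0>0$ and an integer $K_0\ge2$, and put $\eta_n=2^{-n}\eta_0$.

\emph{First fix the geometry.} Let $Y_1$ be a finite union of disjoint congruent open cubes with closures in $Y_0$, such that $|Y_0\setminus Y_1|\le\eta_0$. Given $Y_n$, apply Proposition~\ref{prop:stage} with $\eta=\eta_n$ and $K=K_0+n$. This produces $k_n,W_n,F_n,G_n$ and intervals $I_{n,l}$. We take $k_1$ large and $k_n\ge k_{n-1}^3$.

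Then choose $Y_{n+1}\subset Y_n\setminus\supp W_n$ to be a finite union of disjoint congruent open cubes of side at most $2^{-n}$, with $|Y_n\setminus Y_{n+1}|\le2\eta_n$. Put
\[
W=\sum_nW_n,\qquad Y_\infty=\bigcap_nY_n .
\]
The series converges in $C^\infty$, and $\norm W_{C^{K_0}}\le2k_1^{-3/2}$. So $W$ is admissible and as small as we wish. Also $|Y_0\setminus Y_\infty|\le3\eta_0$, and $W=0$ on $Y_\infty$.

On $Y_n$ all the earlier terms of the series vanish. Therefore
\[
\norm{W-W_n}_{C^2(Y_n)}\le\sum_{j>n}k_j^{-3/2}\le k_n^{-3}.
\]
Conclusion (4) of the proposition thus holds at every stage for the same operator $A$.

\emph{Then fix the function.} Let
\[
f=\sum_nf_n,\qquad f_n=[\chi e_{k_n},F_n].
\]
From now on $C$ is independent of $n$. Since $\norm{f_n}_\infty\le C\eta_n$, the function $f$ is continuous. It is supported where $y\in\overline{Y_1}$ and $|\theta|\in\supp\chi$.

We have $\norm{(\chi e_k)''+k^2\chi e_k}\le Ck$. By \eqref{eq:lift} and properties (1) and (2),
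\begin{equation}\label{eq:coarse}
\norm{(A-k_n^2)f_n}\le Ck_n .
\end{equation}
For $j\ne n$, the distance from $k_j^2$ to the window $Z_n=[k_n^2-1,k_n^2+1]$ is at least $\frac12\max(k_j,k_n)^2$. Hence
\[
\norm{S_{Z_n}(f-f_n)}\le C\sum_{j\ne n}\frac{k_j}{\max(k_j,k_n)^2}\le\frac C{k_n}.
\]
There are at most $k_n$ intervals $I_{n,l}\subset Z_n$. By Chebyshev's inequality, $\max_l|S_{I_{n,l}}(f-f_n)|\le1$ outside a set of measure $C/k_n$.

These exceptional sets and those in (4) have summable measures. By the Borel--Cantelli lemma, at almost every point with $y\in\limsup_nG_n$,
\[
\max_l|S_{I_{n,l}}f|\ge\eta_n^{-1}-1\qquad\text{for infinitely many }n .
\]
The windows tend to infinity, so $\limsup_{\lambda\to\infty}|S_\lambda f|=\infty$ at these points.

Almost every $y\in Y_\infty$ belongs to $\limsup_nG_n$. Indeed, fix $n_0$ and consider $Y_\infty\setminus\bigcup_{n\ge n_0}G_n$. By (3), this set occupies at most the fraction $1-c_0$ of each cube of $Y_n$, for every $n\ge n_0$. It therefore has no points of density, and is null.

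Thus \eqref{eq:div} holds on a set $E$ that differs by a null set from
\[
\{y\in Y_\infty,\ |\theta|\notin\supp\chi\}.
\]
This set misses $\supp f$. If $\eta_0$ and $|\supp\chi|$ are small, it fills nearly all of the region over $Y_0$.

\emph{The multiplier condition.} Split the spectrum at $2k_n^2$. Using (2) and \eqref{eq:coarse}, we find
\[
\norm{\omega(A)f_n}\le\omega(2k_n^2)\norm{f_n}+Ck_n\sup_{\lambda\ge2k_n^2}\frac{\omega(\lambda)}{\lambda-k_n^2}
\le C\eta_n+C\frac{\log k_n}{k_n}.
\]
The right side is summable, so $\omega(A)f\in L^2$.

\emph{The starting spaces.} For Theorems~\ref{thm:domain} and~\ref{thm:weyl}, fix a small $\varepsilon'>0$. Choose a smooth convex function $b$ on $\R$ that vanishes on $[\varepsilon',1-\varepsilon']$ and equals one at $0$ and $1$. The domain $\{z\in\R^d:\sum_ib(z_i)<1\}$ is smooth, convex and contained in the unit cube. Its part over $Y_0=(\varepsilon',1-\varepsilon')^m$ is $(0,1)\times Y_0$. Taking $\varepsilon'$ small gives $|E|>(1-\varepsilon)|D|$.

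For the flat torus in Theorem~\ref{thm:manifold}, take $Y_0=(0,2)^m$. For a general manifold, embed the product of a circle and a closed $m$-cube in a coordinate ball inside $O$. A partition of unity gives a metric that is the product metric on this tube and equals $g_0$ outside a compact subset of $O$. Now apply case (M).
\end{proof}

\section{Arbitrary spectral intervals on the line}\label{sec:line}

In dimension one, the frozen operator satisfies the theorems of Rubio de Francia and Carleson. So freezing coefficients says nothing against these two estimates. Lemma~\ref{lem:quasi} shows that both can fail for a smooth potential.

\begin{corollary}[A decaying potential]\label{cor:line}
There are a real $V\in C^\infty(\R)$, tending to zero at infinity with all its derivatives, and a fixed family $\mathcal I$ of disjoint intervals, with the following properties. For $A=-\mathrm d^2/\mathrm dy^2+V$, the square function $T_{\mathcal I}$ is unbounded on $L^p(\R)$ for every $p>2$, and $S^*$ is not of weak type $(2,2)$.
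\end{corollary}

\begin{proof}
Take a sequence of path models, with complexities at most $R_n\to\infty$. Let $Q_n$ be their potentials for $t_n=R_n^{-2C_0-20}$. Let $V$ be the sum of the functions $s_n^{-2}Q_n((y-y_n)/s_n)$, placed on disjoint intervals of lengths $s_n$. We let $s_n$ increase so fast that the $n$th term has $C^n$ norm at most $2^{-n}$.

The dilated functions of Lemma~\ref{lem:quasi} are quasimodes of $A$. As in \eqref{eq:intertwine}, the spectral projections of $A$ reproduce those of the $n$th matrix, with relative $L^2$ error $O(R_n^{-8})$.

For odd $n$, use a model of gain $n$. This rules out the weak type estimate for $S^*$. For even $n$, use two cells of lengths $1-1/n$ and $1/n$, with
\[
J=\begin{pmatrix}1&-1\\-1&1\end{pmatrix}.
\]
Projection onto the eigenvalue $2$ moves a quarter of the energy of $\1_{\Omega_0}$ into the short cell. By H\"older's inequality, $S_I$ has norm at least $cn^{1/2-1/p}$ on $L^p$, where $I=[s_n^{-2}t_n,3s_n^{-2}t_n]$ and $n$ is large. These intervals are disjoint if $s_n$ increases fast enough. They form the family $\mathcal I$.
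\end{proof}

\section{Relation to earlier results}

\subsection{The ingredients}
The eigenvectors in Lemma~\ref{lem:star} form a matrix of Hilbert type. Such matrices underlie the standard proof that the Rademacher--Menshov theorem is sharp \cite{Men23,KS89}. The use of partial Rademacher sums in Lemma~\ref{lem:path} is related to the classical divergent rearrangements of the Haar system; see \cite{KS89}.

The realization of a graph Laplacian by weakly coupled cells goes back to Colin de Verdi\`ere \cite{CdV87}. Lemma~\ref{lem:quasi} is a quantitative version, in which the potential vanishes off a thin set. The functions $[e_k,u]$ are bouncing ball quasimodes, familiar from the study of stadium billiards \cite{Has10}.

From \cite{SS26} we take the question of arbitrary spectral intervals and the plan of placing finite examples at increasing energies. The amplification scheme of that paper is not used. The additional point here is that a boundary which is flat on a large Cantor set can carry infinitely many prescribed matrices while remaining $C^\infty$.

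\subsection{Scope of the obstruction}
Our domains are small perturbations of convex ones, but they are neither convex nor real analytic. The theorems do not settle \eqref{eq:luzin} for the ball, the flat torus or $\R^d$. They do show that a proof for the flat torus cannot rest only on properties preserved by small smooth changes of the metric.

In Theorem~\ref{thm:weyl} the domain depends on $\omega$. For $d=2$ we obtain divergence, but we do not determine the optimal multiplier. We also do not know whether the divergence set can have full measure.

\end{document}
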